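\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newtheorem{example}[lem]{Example}
\newtheorem{remark}[lem]{Remark}
\numberwithin{equation}{section}

\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cB}{\mathcal B}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\QQ}{\mathbf Q}
\newcommand{\FF}{\mathbf F}
\newcommand{\Zpbar}{\overline{\mathbf Z}_p}
\newcommand{\rhobar}{{\overline\rho}}
\newcommand{\kbar}{{\overline\kappa}}
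\newcommand{\Ghat}{\widehat G}
\newcommand{\Rloc}{R^{\mathrm{loc}}}
\newcommand{\br}{\mathbf r}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Sur}{Sur}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\ob}{ob}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\vol}{vol}

\title[A Zero--One Law for Geometric Lifts]{A Zero--One Law for Geometric Lifts of $G$-Valued Galois Representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\rhobar$ be a mod-$p$ Galois representation of a number field with large image in a simple group $G$. When $\rhobar$ is odd, Ramakrishna's method finds a geometric lift at some carefully chosen auxiliary level. We determine what happens at a typical level, with no oddness assumption. Order the squarefree products of Ramakrishna primes by norm. A geometric lift with prescribed local behavior exists at almost all of these levels if $\rhobar$ is odd and the Hodge type is regular, and at almost none of them otherwise. In particular, lifts of a given type almost never exist over an imaginary quadratic field, or for $\GL_n$ with $n\geq3$. We deduce this from the limiting distribution of the global deformation ring, which is that of a Haar-random slice of the local lifting ring. The proofs are unconditional and use no automorphic forms.
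\end{abstract}

\maketitle

\section{Introduction}

\subsection{Geometric Lifts}\label{ss:intro}

Fix a number field $F$ and a finite field $k$ of characteristic $p$ and order $q$, and let $\cO=W(k)$. Let $G$ be a smooth affine $\cO$-group such that $G^0$ is split, simple and adjoint, and $G/G^0$ is constant of order prime to $p$. Write $\fg$ for the Lie algebra of $G_k$, and $G(k)^+$ for the image of the $k$-points of the simply connected cover of $G^0$. Let $\rhobar:\Gamma_F\to G(k)$ be continuous, and let $S$ be a finite set of primes containing those above $p$ and those where $\rhobar$ ramifies.

A principal reason for studying local lifting rings, as Booher, Cotner and Tang do in \cite{BCT}, is to lift $\rhobar$ to a representation which is geometric in the sense of Fontaine and Mazur. The method of Ramakrishna \cite{Ram}, extended to general groups in \cite{Pat,FKP,NP}, does this for odd $\rhobar$ after allowing ramification at a specially constructed set of primes. It leaves two questions open:
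\begin{itemize}
\item Are the auxiliary sets which carry a lift rare or typical?
\item What happens when $\rhobar$ is not odd?
\end{itemize}
The second question includes the representations attached to torsion in the cohomology of Bianchi groups and of $\GL_n(\mathbf Z)$. For these, dimension counts suggest that a lift is an accident \cite{CM,CV}. However, a dimension count bounds a deformation ring only from below, so it cannot show that accidents are uncommon.

We answer both questions for representations with large image. Let $\kappa$ be the $p$-adic cyclotomic character, and let $L$ be the field cut out by $\rhobar$ and $\kbar$. Say that $\gamma\in\Gal(L/F)$ is of \emph{Ramakrishna type} if $t=\rhobar(\gamma)$ lies in a split maximal torus $T$ of $G^0_k$, no root takes the value $1$ on $t$, and exactly one root $\alpha$ satisfies $\alpha(t)=\kbar(\gamma)$. The following hypotheses are in force throughout.
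\begin{enumerate}[(H1)]
\item The image of $\rhobar$ contains $G(k)^+$.
\item The prime $p\geq5$ is very good for $G^0$, and $H^1(G(k)^+,\fg)=0$.
\item We are given a nonempty conjugation-stable set $C\subset\Gal(L/F)$ of elements of Ramakrishna type.
\end{enumerate}
Given (H1), hypothesis (H2) holds and such a $C$ exists once $[F(\mu_p):F]$ is large in terms of $G$ (Lemma~\ref{lem:hyp}).

Let $\cP$ be the set of primes outside $S$ with Frobenius in $C$. For $\PGL_2$ these are classical level-raising primes with $Nw\not\equiv\pm1\pmod p$. A \emph{level} is a finite set $Q\subset\cP$. We order levels by $N(Q)=\prod_{w\in Q}Nw$, and ``almost all'' refers to natural density in this ordering. A lift of $\rhobar$ has \emph{level $Q$} if it is unramified outside $S\cup Q$ and satisfies Ramakrishna's local condition (Definition~\ref{def:special}) at each prime of $Q$. A characteristic zero lift whose ramified primes outside $S$ are exactly those of $Q$ automatically has level $Q$.

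Let $R_v^\square$ be the lifting ring of $\rhobar|_{\Gamma_v}$. A \emph{local type} $\cC$ consists of a finite extension $E\subset\overline\QQ_p$ of $\cO[1/p]$ and, for each $v\in S$, a nonempty union $\cC_v$ of irreducible components. For $v\nmid p$ these are components of $\Spec(R_v^\square\otimes_\cO E)$. For $v\mid p$ they are components of its potentially semistable locus for a fixed inertial type and Hodge type. The Hodge types give a class of parabolic subgroups $P_\iota$ for each $\iota:F\to\overline\QQ_p$, and the \emph{defect} of $\cC$ is
\[
\ell_0=\sum_{v\mid\infty}\dim\fg^{\Gamma_v}-\sum_\iota\dim G^0/P_\iota\ \geq\ 0 .
\]
It vanishes exactly when $F$ is totally real, $\rhobar$ is odd, and the Hodge types are regular.

\begin{thm}[see Section~\ref{ss:geometric}]\label{thm:main}
Let $\cC$ be a local type of defect $\ell_0$.
\begin{enumerate}
\item If $\ell_0=0$, then for almost all $Q$ there is a lift $\Gamma_F\to G(\Zpbar)$ of type $\cC$ and level $Q$, and there are only finitely many up to conjugacy.
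\item If $\ell_0>0$, then for almost all $Q$ there is no such lift.
\end{enumerate}
\end{thm}

Part (2) is the main point. Calegari has constructed particular even two-dimensional representations with no geometric lift \cite{Cal}, and lifts of Bianchi torsion classes at higher level are investigated in \cite{CD}. We know of no earlier density zero theorem of this generality. In the direction of (1), automorphy lifting gives lifts at every level for $\GL_2$ and unitary groups under suitable hypotheses \cite{KW,BLGGT,EGPZ}. For general $G$, such as $E_8$, the results of \cite{Pat,FKP} supply only specially constructed levels.

Applying (2) to $\PGL_n$ gives the following.

\begin{cor}\label{cor:gln}
Let $n\geq2$, let $\overline r:\Gamma_F\to\GL_n(k)$ be unramified outside $S$ with image containing $\SL_n(k)$, and assume $[F(\mu_p):F]$ is large in terms of $n$. Suppose that $n\geq3$ or that $F$ has a complex place. Fix Hodge--Tate weights and inertial types above $p$. Then for almost all $Q$, no potentially semistable lift of $\overline r$ with these invariants has $Q$ as its set of ramified primes outside $S$.
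\end{cor}

In the ordinary case the method also allows the weight to vary. The next corollary is proved in Appendix~\ref{app:hida}, where its terms are defined.

\begin{cor}\label{cor:hida}
Let $F$ be imaginary quadratic with $p$ split, and let $G$ be connected. Suppose that $\rhobar$ is nearly ordinary and generic above $p$. For almost all $Q$, the generic fiber of the nearly ordinary deformation ring of level $Q$ has dimension $\rank G$, but only finitely many of its points have conjugate self-dual weight.
\end{cor}

The algebraic weights of cohomological cusp forms are conjugate self-dual. So this is a Galois-theoretic form, at almost all levels, of the scarcity of classical points in Hida families predicted in \cite{CM,APS}. Individual deformation spaces with few automorphic points are constructed in \cite{CM,Chi}.

\begin{remark}
Theorem~\ref{thm:main}(2) is not caused by an obstruction modulo a fixed power of $p$. Whatever the defect, any local lifts modulo $p^n$ at $S$ come from a global lift modulo $p^n$ at a positive proportion of levels (Corollary~\ref{cor:torsion}).
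\end{remark}

\begin{remark}
We make no claim for small residual images or for ramification at primes outside $S\cup\cP$, and we give no rate of convergence. Part (2) does not say that there is no lift at any level, which would be false for the reduction of a geometric representation. In part (1) we do not prove that the lifts ramify at every prime of $Q$, although purity would imply this.
\end{remark}

\subsection{Random Deformation Rings}\label{ss:random}

Theorem~\ref{thm:main} follows from a description of the whole deformation ring at a random level. Let $\Rloc$ be any nonzero quotient of $\widehat\bigotimes_{v\in S}R_v^\square$ whose functor of points is stable under conjugation by $\Ghat^S$. It may be singular, and it need not be a product over $S$. Let $R_Q$ be the ring representing deformations of level $Q$ whose restrictions to $S$ factor through $\Rloc$. Put
\[
h=\sum_{v\mid\infty}\dim\fg^{\Gamma_v},\qquad e=h+|S|\dim\fg,\qquad d=\dim\Rloc-e .
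\]
The expected Krull dimension of $R_Q$ is $d$. Our model for $R_Q$ is the random ring
\begin{equation}\label{eq:model}
\mathsf R_g=\Rloc[\![x_1,\dots,x_g]\!]/(f_1,\dots,f_{g+e}),
\end{equation}
where the $f_i$ are independent and Haar distributed in the maximal ideal.

\begin{thm}[see Theorems~\ref{thm:law}, \ref{thm:dim} and \ref{thm:equi}]\label{thm:intro2}
\leavevmode
\begin{enumerate}
\item For every $n$ and every finite local $\cO$-algebra $A$, the levels with $R_Q/\fm^n\cong A$ have density $\lim_{g\to\infty}\operatorname{Prob}(\mathsf R_g/\fm^n\cong A)$.
\item For almost all $Q$ we have $\dim R_Q=\max(0,d)$.
\item If $\Rloc$ is formally smooth over $\cO$ and $d=1$, then $R_Q=\cO$ for a set of levels of density $\prod_{i\geq1}(1-q^{-i})$. The restrictions to $S$ of the resulting lifts are equidistributed, up to conjugacy, in $\Hom(\Rloc,\cO)$.
\end{enumerate}
\end{thm}

Part (3) is a $p$-adic analogue of the vertical Sato--Tate law. Away from $p$ one may take the formally smooth minimally ramified components of \cite{BCT}, and the global lifts then fill these out uniformly.

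The rings $R_Q$ were studied for $\GL_2$ in \cite{KR}. Other statistical questions about deformation rings appear in \cite{RW,Utt}. The model \eqref{eq:model} imitates the random presentations of \cite{LW}, and recovering the law of a random ring from its numbers of surjections follows \cite{SW}.

The essential task is therefore to compute the average number of surjections $R_Q\to A$. Here is an outline.
\begin{enumerate}
\item Induct along a small extension $A\to B$. The lifts to $A$ of a deformation over $B$ are governed by a Selmer group and by an obstruction which depends nonlinearly on $Q$.
\item Show that a typical deformation over $B$ is \emph{unramified} at many primes of its level. Such primes can be deleted and chosen afresh without changing the deformation.
\item As these primes vary, the lifts to $A$ are the solutions of an inhomogeneous linear system. Its diagonal entries resemble the spin symbols of \cite{FIMR}, and we do not control them. Cancellation in the off-diagonal entries is enough.
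\item The Chebotarev theorem is needed in fields which depend on $Q$. A theorem of Lemke Oliver and Smith \cite{LOS} provides it outside a negligible set of levels.
\end{enumerate}
Using two primes to get around the behavior of a cocycle at its own prime goes back to \cite{KLR}. Bilinear estimates play a similar part in \cite{HB,FK,Smi}, and our bound for Selmer groups uses the Markov chain viewpoint of \cite{KMR}.

\subsection{Outline of the Paper}
Section~\ref{sec:primes} contains the Galois cohomology and Section~\ref{sec:sums} the analytic estimates. Section~\ref{sec:moments} combines them to count deformations over Artinian rings. Section~\ref{sec:rings} deduces Theorems~\ref{thm:main} and \ref{thm:intro2}. Some group-theoretic facts are collected in Appendix~\ref{app:groups}.

\subsection{Notation and Terminology}
Coefficient rings are complete local Noetherian $\cO$-algebras with residue field $k$. We write $\Ghat(A)$ for the kernel of $G(A)\to G(k)$, and a deformation is a $\Ghat(A)$-conjugacy class of lifts. A small extension is a surjection $A\to B$ of Artinian coefficient rings whose kernel $k\epsilon$ has length one.

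For a place $v$, the group $\Gamma_v$ is a decomposition group, and for a prime $w$, the element $\Fr_w$ is an arithmetic Frobenius. We identify the Tate dual of $\fg$ with $\fg(1)$ by an invariant form, and write $\langle\,,\rangle_v$ for the $k$-valued local pairing. We use Poitou--Tate duality and the Greenberg--Wiles formula as in \cite[Chapter VIII]{NSW}. Since $p$ is odd, archimedean places have no higher cohomology. Fix a nontrivial character $\psi:k\to\mathbf C^\times$.

Let $\cQ(X)$ be the set of levels of norm at most $X$. A quantity is \emph{negligible} if it is $O_\nu(X(\log X)^{-\nu})$ for every $\nu$. Implied constants may depend on all fixed data, but never on $X$ or $Q$.

\section{Ramakrishna Primes}\label{sec:primes}

\subsection{The Local Condition}

Let $\widetilde C\subset\Gamma_F$ be the preimage of $C$. For $\gamma\in\widetilde C$, the number $\kbar(\gamma)$ is a simple eigenvalue of $\Ad\rhobar(\gamma)$. So if $g\in G(A)$ lifts $\rhobar(\gamma)$, the characteristic polynomial of $\Ad g$ has a unique root of the form $\kappa(\gamma)(1+y(g,\gamma))$ with $y(g,\gamma)\in\fm_A$. For a small extension and $Z\in\fg$, first order perturbation of this eigenvalue gives
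\begin{equation}\label{eq:perturb}
y((1+\epsilon Z)g,\gamma)=y(g,\gamma)+\epsilon\lambda_\gamma(Z).
\end{equation}
Here $\lambda_\gamma$ is the projection of $\fg$ to $\operatorname{Lie}T$ followed by $d\alpha$, which is a nonzero linear form.

For a lift $\rho$ put $y(\rho,\gamma)=y(\rho(\gamma),\gamma)$. For $c\in H^1(\Gamma_F,\fg)$ put $y(c,\gamma)=\lambda_\gamma(c(\gamma))$, which is the same construction over $k[\epsilon]$. Both are class functions of $\gamma$. For $w\in\cP$ we write $y_w(\cdot)=y(\cdot,\Fr_w)$, for local as well as global objects.

\begin{lem}\label{lem:local}
Let $w\in\cP$ and let $\sigma$ generate the tame inertia at $w$. Every lift $r:\Gamma_w\to G(A)$ is $\Ghat(A)$-conjugate to one with
\[
r(\Fr_w)\in T(A),\qquad r(\sigma)=u_\alpha(x),\qquad x\in\fm_A,\qquad x\,y_w(r)=0 .
\]
Conversely, any such data lifting $\rhobar(\Fr_w)$ define a lift. The element $y_w(r)$ does not depend on the choice of $\Fr_w$.
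\end{lem}

\begin{proof}
Here $T$ has been lifted to $\cO$, and $u_\alpha$ is the root homomorphism. The lift is tame because $\Ghat(A)$ is pro-$p$. As $t=\rhobar(\Fr_w)$ is regular, we may conjugate $r(\Fr_w)$ into $T(A)$. To see that $r(\sigma)$ then lies in the root group, induct along small extensions. Write $r(\sigma)=(1+\epsilon Z)u_\alpha(x)$, where $Z$ has no $\alpha$-component. The relation $\Fr_w\sigma\Fr_w^{-1}=\sigma^{Nw}$ gives $(\Ad t-Nw)Z=0$, so $Z=0$. The same relation now reads $x\,y_w(r)=0$. The last claim holds because multiplying an element of $T(A)$ by an element of the root group does not change its adjoint characteristic polynomial.
\end{proof}

\begin{defn}\label{def:special}
A lift $r$ of $\rhobar|_{\Gamma_w}$ is \emph{special} if $y_w(r)=0$.
\end{defn}

This is the condition of \cite{Ram,Pat}. By Lemma~\ref{lem:local}, special lifts extend to special lifts along small extensions, and a ramified lift over a domain is special. Taking $A=k[\epsilon]$, we see that
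\[
\Xi_w=H^1(\Gamma_w,\fg)/H^1_{\mathrm{ur}}(\Gamma_w,\fg)
\]
is a line, and that the kernel of $y_w$ on $H^1(\Gamma_w,\fg)$ has dimension $\dim\fg^{\Gamma_w}$. The local pairing identifies $\Xi_w$ with the dual of $H^1_{\mathrm{ur}}(\Gamma_w,\fg(1))$.

\subsection{Full Deformations and Test Functions}

A lift $\rho$ of $\rhobar$ to an Artinian ring $A$ is \emph{full} if its image contains $\Ghat(A)$. The next lemma is proved in Appendix~\ref{app:groups}.

\begin{lem}\label{lem:groups}
\leavevmode
\begin{enumerate}
\item The $\FF_p[\Gamma_F]$-modules $\fg$ and $\fg(1)$ are irreducible, nontrivial and not isomorphic. If $M$ is either of them, each nonzero class in $H^1(\Gamma_F,M)$ restricts to a surjection $\Gamma_L\to M$.
\item A homomorphism $R_Q\to A$ is surjective if and only if the associated deformation is full.
\item If $\rho$ is full, then $\rho(\Gamma_{L(\mu_{p^\infty})})=\Ghat(A)$.
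\end{enumerate}
\end{lem}

In particular $\fg^{\Gamma_F}=0$, so lifts have trivial centralizer in $\Ghat(A)$ and the rings $R_Q$ exist.

\begin{defn}
A \emph{test function} is a class function $f:\Gamma_F\to\mathbf C$ which is supported on $\widetilde C$, is bounded by $1$, has Haar integral zero, and factors through a finite Galois extension of $F$. It is a \emph{$(D,\Sigma)$-test function} if this extension can be chosen of degree at most $D$ and unramified at the primes outside $\Sigma$.
\end{defn}

For $\phi\in H^1(\Gamma_F,\fg(1))$ and $\gamma\in\widetilde C$, let $z(\phi,\gamma)$ be $1$ if $\phi(\gamma)$ lies in the hyperplane $(\gamma-1)\fg(1)$, and $0$ otherwise. If $\phi$ is unramified at $w\in\cP$, then $z(\phi,\Fr_w)=1$ exactly when $\phi|_{\Gamma_w}=0$, and
\begin{equation}\label{eq:z}
\sum_{\xi\in\Xi_w}\psi(\langle\xi,\phi\rangle_w)=q\,z(\phi,\Fr_w).
\end{equation}

\begin{lem}\label{lem:test}
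Let $A\to B$ be a small extension and let $\rho$ be a full lift to $B$. The following functions of $\gamma\in\widetilde C$, extended by zero, are test functions:
\begin{enumerate}[(a)]
\item $\one[y(\rho,\gamma)=0]-|\fm_B|^{-1}$;
\item $\one[y(\rho,\gamma)=0]\,\psi(a\,y(\rho',\gamma)/\epsilon)$, where $\rho'$ is a full lift of $\rho$ to $A$ and $a\in k^\times$;
\item $\one[y(\rho,\gamma)=0]\,(z(\phi,\gamma)-q^{-1})$, where $0\neq\phi\in H^1(\Gamma_F,\fg(1))$;
\item $\psi(y(c,\gamma))\,z(\phi,\gamma)$, where $0\neq c\in H^1(\Gamma_F,\fg)$ and $\phi$ is arbitrary.
\end{enumerate}
Their degrees are bounded in terms of $|A|$. Outside $S$, they ramify only where the lifts and classes appearing in them do.
\end{lem}

\begin{proof}
By \eqref{eq:perturb} and induction on length, $y(g,\gamma)$ is uniformly distributed in $\fm_A$ as $g$ runs over all lifts of $\rhobar(\gamma)$ to $G(A)$. By Lemma~\ref{lem:groups}(3), the function $y(\rho',\cdot)$ is therefore uniformly distributed on each coset of $\Gamma_{L(\mu_{p^\infty})}$ in $\widetilde C$. The same holds for $\rho$. This proves (a) and (b).

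For (c), let $L'$ be the extension of $L$ cut out by $\rho$ and by the image of $\kappa$ in $B^\times$. The $\Gamma_F$-composition factors of $\Gal(L'/L)$ are trivial or isomorphic to $\fg$. By Lemma~\ref{lem:groups}(1), $\phi$ still maps $\Gamma_{L'}$ onto $\fg(1)$. So on each coset of $\Gamma_{L'}$ the first factor is constant and the second has mean zero.

For (d), let $L'$ be the extension of $L$ cut out by $\phi$. In the same way $c(\Gamma_{L'})=\fg$, and the claim follows since $\lambda_\gamma\neq0$. The final assertions are clear.
\end{proof}

\subsection{Selmer Groups}\label{ss:selmer}

For a level $Q$, define $\mathscr L_v\subset H^1(\Gamma_v,\fg)$ to be zero for $v\in S$, the kernel of $y_v$ for $v\in Q$, and the unramified subspace otherwise. Let $\Sel_Q\subset H^1(\Gamma_F,\fg)$ be the associated Selmer group, and let $\Sel_Q^*\subset H^1(\Gamma_F,\fg(1))$ be the dual Selmer group. The Greenberg--Wiles formula gives
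\begin{equation}\label{eq:GW}
|\Sel_Q|\prod_{v\in S}|\fg^{\Gamma_v}|=q^{-h}|\Sel_Q^*| .
\end{equation}
Write $s(Q)=\dim\Sel_Q$.

\begin{lem}\label{lem:step}
Let $w\in\cP\setminus Q$. Then $s(Q\cup\{w\})\leq s(Q)+1$. If $y_w$ is nonzero on $\Sel_Q$ and some class in $\Sel_Q^*$ is nonzero at $w$, then $s(Q\cup\{w\})=s(Q)-1$.
\end{lem}

\begin{proof}
The classes in $\Sel_{Q\cup\{w\}}$ which are unramified at $w$ form the kernel of $y_w$ on $\Sel_Q$, and they have codimension at most one. If $\phi\in\Sel^*_Q$ is nonzero at $w$, then reciprocity against $\phi$ shows that every class in $\Sel_{Q\cup\{w\}}$ is unramified at $w$.
\end{proof}

By Lemma~\ref{lem:test}(c),(d) and the Chebotarev theorem, each nonzero class with values in $\fg$ or $\fg(1)$ is nonzero at some prime. We may therefore fix a finite set $S_1\supset S$ such that, for both modules, no nonzero class unramified outside $S_1$ vanishes at every prime of $S_1$. Poitou--Tate duality then allows us to fix, for each $w\in\cP\setminus S_1$, the following classes unramified outside $S_1\cup\{w\}$:
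\begin{itemize}
\item for each $\xi\in\Xi_w$, a class $c_{w,\xi}\in H^1(\Gamma_F,\fg)$ with image $\xi$ in $\Xi_w$, where $c_{w,0}=0$;
\item a class $\phi_w\in H^1(\Gamma_F,\fg(1))$ with $\langle b,\phi_w\rangle_w=y_w(b)$ for all $b\in H^1_{\mathrm{ur}}(\Gamma_w,\fg)$.
\end{itemize}
For distinct $w,w'\in\cP\setminus S_1$, reciprocity gives
\begin{equation}\label{eq:recip}
y_w(c_{w',\xi'})=-\langle\xi',\phi_w\rangle_{w'}-\sum_{v\in S_1}\langle c_{w',\xi'},\phi_w\rangle_v .
\end{equation}

To treat all local conditions at once, we prescribe the restrictions to $S$ completely.

\begin{defn}
Let $\br=(r_v)_{v\in S}$ be a tuple of lifts of the $\rhobar|_{\Gamma_v}$ to an Artinian ring $A$. An \emph{$\br$-framed deformation} is a class of tuples $(\rho,(g_v)_{v\in S})$, where $\rho$ lifts $\rhobar$, $g_v\in\Ghat(A)$, and $\rho|_{\Gamma_v}=g_vr_vg_v^{-1}$. The equivalence is $(\rho,(g_v))\sim(g\rho g^{-1},(gg_v))$ for $g\in\Ghat(A)$. Let $\cF_Q(\br)$ be the set of full $\br$-framed deformations of level $Q$.
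\end{defn}

We usually omit the $g_v$ from the notation. Let $A\to B$ be a small extension, let $\br_B$ be the reduction of $\br$, and let $\rho$ be an $\br_B$-framed deformation of level $Q$. Let $w_1,\dots,w_m\in\cP\setminus Q$ be distinct, and let $\xi\in\prod_i\Xi_{w_i}$. Define $\Lambda(\xi)$ to be the set of $\br$-framed deformations lifting $\rho$ which are unramified outside $S\cup Q\cup\{w_1,\dots,w_m\}$, are special at $Q$, and differ at each $w_i$ from an unramified lift by a class with image $\xi_i$. They are not required to be special at the $w_i$.

\begin{prop}\label{prop:lifting}
The representation $\rho$ has a lift $\tilde\rho$ to $A$ which is unramified outside $S_1\cup Q$. Moreover, there is a linear form $\ob$ on $\Sel_Q^*$, independent of the $w_i$ and of $\xi$, such that
\[
|\Lambda(\xi)|=q^{-h}\sum_{\phi\in\Sel_Q^*}\psi\Big(\ob(\phi)+\sum_i\langle\xi_i,\phi\rangle_{w_i}\Big).
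\]
In particular $|\Lambda(\xi)|\leq|\Sel_Q^*|$.
\end{prop}

\begin{proof}
Fix a representative $(\rho,(g_v))$. At each prime $v$ choose a lift $r_v^0$ of $\rho|_{\Gamma_v}$ as follows. For $v\in S$, take the conjugate of $r_v$ by a lift of $g_v$. Take a special lift for $v\in Q$, and an unramified lift elsewhere. Thus the obstruction in $H^2(\Gamma_{F,S_1\cup Q},\fg)$ is locally trivial. It vanishes by duality and the choice of $S_1$, which gives $\tilde\rho$.

Let $b_v\in H^1(\Gamma_v,\fg)$ be the class of the difference between $r_v^0$ and $\tilde\rho|_{\Gamma_v}$. The deformations lifting $\rho$ are the $(1+\epsilon c)\tilde\rho$ for $c\in H^1(\Gamma_F,\fg)$. Such a deformation underlies an element of $\Lambda(\xi)$ exactly when
\begin{equation}\label{eq:conditions}
c|_{\Gamma_v}\in b_v+\xi_v+\mathscr L_v\qquad\text{for all }v,
\end{equation}
where $\xi_{w_i}=\xi_i$ and $\xi_v=0$ otherwise. It then underlies exactly $\prod_{v\in S}|\fg^{\Gamma_v}|$ elements.

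Put $\ob(\phi)=\sum_v\langle b_v,\phi\rangle_v$. By Poitou--Tate duality, \eqref{eq:conditions} is solvable if and only if $\ob+\sum_i\langle\xi_i,\cdot\rangle_{w_i}$ vanishes on $\Sel^*_Q$. In that case the solutions form a coset of $\Sel_Q$. The formula now follows from \eqref{eq:GW}.
\end{proof}

\section{Sums over Primes}\label{sec:sums}

Let $\theta=|C|/[L:F]$. The Chebotarev theorem and Wirsing's mean value theorem \cite{Wir} give constants $c_0$ and $c_1>0$ with
\begin{equation}\label{eq:count}
\Theta(X):=\sum_{w\in\cP,\,Nw\leq X}\frac1{Nw}=\theta\log\log X+c_0+o(1),\qquad|\cQ(X)|\sim c_1X(\log X)^{\theta-1}.
\end{equation}
For each fixed $K\geq1$ we also have the crude bound
\begin{equation}\label{eq:crude}
\sum_{Q\in\cQ(X)}\frac{K^{|Q|}}{N(Q)}\leq\exp(K\Theta(X))\ll(\log X)^K .
\end{equation}
A saving of an arbitrary power of $\log X$ therefore absorbs any factor $K^{|Q|}$.

\subsection{The Chebotarev Theorem at Most Levels}

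Write $\Delta_M$ for the absolute discriminant of a number field $M$. We need two results on a nontrivial Galois extension $M/F$ of degree at most $D$ and a faithful irreducible character $\chi$ of its group. Both concern the estimate
\begin{equation}\label{eq:cheb}
\sum_{Nw\leq y}\chi(\Fr_w)\ll y\exp(-c\sqrt{\log y}),
\end{equation}
where the sum is over unramified primes, and $c>0$ and the implied constant do not depend on $M$.

\begin{thm}[{\cite[Definition 1.8, Theorem 1.9]{LOS}}]\label{thm:LOS}
Fix $D$ and $0<\varepsilon<1$. There is a set of exceptional extensions, of which $O(\Delta^{2\varepsilon})$ have $\Delta_M\leq\Delta$, such that for every other $M$ the estimate \eqref{eq:cheb} holds for all $y\geq(\log\Delta_M)^{2+D/(2\varepsilon)}$.
\end{thm}

The second result is of Siegel--Walfisz type: for fixed $D$ and $c_2$, the estimate \eqref{eq:cheb} holds for every $M$ with $\Delta_M\leq(\log y)^{c_2}$. Indeed, \cite[Theorem 1.3]{LO} gives it in this range up to a term $O(y^\beta)$, where $\beta$ is a possible exceptional zero of $\zeta_M$. Stark's reduction to a quadratic subfield \cite[Lemma 8]{Sta} and Siegel's theorem give $1-\beta\gg\Delta_M^{-1/(2c_2)}\geq(\log y)^{-1/2}$.

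\begin{prop}\label{prop:cheb}
Fix $D,K,\nu\geq1$ and $0<\delta<1$. For large $X$ there is a collection $\cB$ of nonempty finite sets of primes, with
\begin{equation}\label{eq:bad}
\sum_{\Sigma\in\cB}\frac{K^{|\Sigma|}}{N(\Sigma)}\leq(\log X)^{-\nu},
\end{equation}
having the following property. Call $Q\in\cQ(X)$ \emph{good} if it contains no member of $\cB$. If $Q$ is good and $f$ is a $(D,S_1\cup Q)$-test function, then
\[
\Big|\sum_{Nw\leq y,\ w\notin S_1\cup Q}f(\Fr_w)\Big|\leq y(\log X)^{-\nu}\qquad\text{for all }y\geq\exp((\log X)^\delta).
\]
\end{prop}

\begin{proof}
For $M/F$ Galois of degree at most $D$, let $\Sigma(M)$ be its set of ramified primes outside $S_1$. The usual bound for the different gives $\Delta_M\ll N(\Sigma(M))^D$. Apply Theorem~\ref{thm:LOS} with $\varepsilon=1/(8D)$. Let $\cB$ consist of the sets $\Sigma(M)$ with $M$ exceptional and $\Delta_M>(\log X)^{4D(\nu+1)}$. These sets are nonempty for large $X$. Since $K^{|\Sigma|}\ll N(\Sigma)^{1/2}$, the sum in \eqref{eq:bad} is $\ll\sum_M\Delta_M^{-1/(2D)}$. By dyadic summation this is $\ll(\log X)^{-\nu-1}$.

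Now let $Q$ be good. The function $f$ is a combination of at most $D$ nontrivial irreducible characters, with coefficients bounded by $1$. Each is a faithful character for some $M$ with $\Sigma(M)\subset Q$, and so $\log\Delta_M\ll\log X$. Either $M$ is not exceptional, or $\Delta_M\leq(\log y)^{4D(\nu+1)/\delta}$. In both cases \eqref{eq:cheb} applies in the stated range. Omitting the $O(\log X)$ primes of $S_1\cup Q$ is harmless.
\end{proof}

Subsets of good levels are good. By \eqref{eq:crude} and \eqref{eq:bad},
\begin{equation}\label{eq:notgood}
\sum_{Q\in\cQ(X)\text{ not good}}\frac{K^{|Q|}}{N(Q)}\ll(\log X)^{K-\nu}.
\end{equation}

\subsection{Linear and Bilinear Sums}

The primes that we will vary lie in the set
\[
\cI=\{w\in\cP:Y_0<Nw\leq Y_1\},\qquad Y_0=\exp((\log X)^{1/3}),\qquad Y_1=\exp((\log X)^{2/3}).
\]
We take $X$ large enough that $\cI$ is disjoint from $S_1$.

\begin{prop}\label{prop:linear}
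For fixed $D$ and $K$, the sum
\[
\sum_{Q\in\cQ(X)}K^{|Q|}\sup_f\Big|\sum_{w\in\cI\setminus Q,\ Nw\leq X/N(Q)}f(\Fr_w)\Big|
\]
is negligible, where $f$ runs over the $(D,S_1\cup Q)$-test functions.
\end{prop}

\begin{proof}
Use Proposition~\ref{prop:cheb} with $\delta=1/3$. The inner sum is always $O(X/N(Q))$, and it is at most $2(\log X)^{-\nu}X/N(Q)$ for good $Q$. By \eqref{eq:crude} and \eqref{eq:notgood} the total is $O(X(\log X)^{K-\nu})$, and $\nu$ is arbitrary.
\end{proof}

\begin{prop}\label{prop:bilinear}
Let $a\in k^\times$ and $b\in k$. Let $\omega$ and $\omega'$ be complex functions bounded by $1$ on the set of pairs $(w,\xi)$ with $w\in\cI$ and $\xi\in\Xi_w$, and suppose that $\omega(w,0)=0$. Then for every $\nu$, uniformly in $\omega$, $\omega'$ and $H>0$,
\[
\sum_{\substack{(w,\xi),\,(w',\xi')\\ w\neq w',\ Nw\,Nw'\leq H}}\omega(w,\xi)\,\omega'(w',\xi')\,\psi\big(a\,y_{w'}(c_{w,\xi})+b\,y_w(c_{w',\xi'})\big)\ll_\nu H(\log X)^{-\nu}.
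\]
\end{prop}

\begin{proof}
Split the sum into $O(1)$ parts according to the restrictions of $c_{w',\xi'}$ and $\phi_w$ to the primes of $S_1$. By \eqref{eq:recip}, we may then replace the argument of $\psi$ by
\[
a\,y_{w'}(c_{w,\xi})-b\langle\xi',\phi_w\rangle_{w'} .
\]

First consider the corresponding sum $U$ over a rectangle $Nw\leq x$, $Nw'\leq x'$, where $x,x'\in[Y_0,Y_1]$. The Cauchy--Schwarz inequality and \eqref{eq:z} give
\[
|U|^2\ll x'\sum_{(w_1,\xi_1),(w_2,\xi_2)}\Big|\sum_{\substack{w'\in\cI\setminus\{w_1,w_2\}\\ Nw'\leq x'}}\psi(y_{w'}(c))\,z(\phi,\Fr_{w'})\Big| .
\]
Here $Nw_i\leq x$, $\xi_i\neq0$, $c=a(c_{w_1,\xi_1}-c_{w_2,\xi_2})$ and $\phi=b(\phi_{w_1}-\phi_{w_2})$. If $w_1\neq w_2$ then $c$ is ramified at $w_1$, so the summand is a test function by Lemma~\ref{lem:test}(d). If moreover $\{w_1,w_2\}$ is good, the inner sum is $O(x'(\log X)^{-\nu})$. By \eqref{eq:bad}, the remaining pairs number $O(x+x^2(\log X)^{-\nu})$. Hence $U\ll xx'(\log X)^{-\nu/2}$ for every $\nu$.

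For the original sum we may assume $H>Y_0^2$. Put $\eta=(\log X)^{-\nu}$, and divide the range of $Nw$ into $O(\eta^{-1}\log X)$ intervals whose endpoints have ratio at most $1+\eta$. On the interval with upper endpoint $x$, replace the condition $Nw\,Nw'\leq H$ by $Nw'\leq H/x$. The pairs which are lost satisfy $H/(1+\eta)<Nw\,Nw'\leq H$. Counting ideals, there are $O(\eta H+H^{1-1/[F:\QQ]})=O(\eta H)$ of them. What remains is a union of rectangles with $xx'\leq H$, once the lower endpoints are absorbed into $\omega$. Apply the previous bound to these with exponent $4\nu+2$ in place of $\nu$.
\end{proof}

\subsection{Moments of Selmer Groups}

\begin{prop}\label{prop:selmer}
For every $j\geq1$ we have $\sum_{Q\in\cQ(X)}|\Sel_Q^*|^j\ll_j|\cQ(X)|$.
\end{prop}

\begin{proof}
By \eqref{eq:GW} it is enough to bound the average of $K^{s(Q)}$ for each $K\geq4$. Apply Proposition~\ref{prop:cheb} with $\delta=1/(16K)$ and $\nu=K$, and write $\Theta=\Theta(X)$.

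Let $Q$ be good and let $w\in\cP\setminus Q$. The two ways in which the hypothesis of the second claim of Lemma~\ref{lem:step} can fail have indicator functions
\[
\frac1{|\Sel_Q|}\sum_{c\in\Sel_Q}\psi(y_w(c))\qquad\text{and}\qquad\frac{q}{(q-1)|\Sel_Q^*|}\sum_{\phi\in\Sel^*_Q}\big(z(\phi,\Fr_w)-q^{-1}\big).
\]
The terms with $c\neq0$ or $\phi\neq0$ are test functions, by Lemma~\ref{lem:test}(d) with $\phi=0$ and Lemma~\ref{lem:test}(c) with $B=k$. Sum against $1/Nw$ for $Nw\leq X$, using partial summation above $\exp((\log X)^\delta)$ and the trivial bound below. The primes at which the hypothesis fails then have total weight at most
\[
(2q^{-s(Q)}+\delta)\,\Theta+O(1).
\]
This is at most $\Theta/(4K)$ once $X$ is large and $s(Q)\geq s_0$, where $s_0$ depends only on $K$. So Lemma~\ref{lem:step} gives, for every good $Q$,
\[
\sum_{w\in\cP\setminus Q,\ Nw\leq X}\frac{K^{s(Q\cup\{w\})}}{Nw}\leq\Theta\Big(\tfrac12K^{s(Q)}+K^{s_0}\Big).
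\]
Let $H_n$ be the sum of $K^{s(Q)}/N(Q)$ over good $Q$ with $|Q|=n$. Since subsets of good levels are good,
\[
(n+1)H_{n+1}\leq\Theta\Big(\tfrac12H_n+K^{s_0}\frac{\Theta^n}{n!}\Big).
\]
By induction $H_n\leq\max(K^{s(\emptyset)},2K^{s_0})\,\Theta^n/n!$. For the levels which are not good, use $s(Q)\leq s(\emptyset)+|Q|$ and \eqref{eq:notgood}. Altogether
\begin{equation}\label{eq:logmoment}
\sum_{Q\in\cQ(X)}\frac{K^{s(Q)}}{N(Q)}\ll\exp(\Theta)\ll(\log X)^\theta .
\end{equation}

We remove the weight by a standard device from the theory of multiplicative functions. We have $\log X\leq X/N(Q)+\sum_{w\in Q}\log Nw$. By Lemma~\ref{lem:step} and Chebyshev's bound,
\[
\log X\sum_{Q\in\cQ(X)}K^{s(Q)}\leq\sum_{Q\in\cQ(X)}K^{s(Q)}\Big(\frac X{N(Q)}+K\sum_{Nw\leq X/N(Q)}\log Nw\Big)\ll X\sum_{Q\in\cQ(X)}\frac{K^{s(Q)}}{N(Q)} .
\]
Now apply \eqref{eq:logmoment} and \eqref{eq:count}.
\end{proof}

\section{Counting Deformations}\label{sec:moments}

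This section is devoted to the following theorem, from which the results of the introduction are deduced.

\begin{thm}\label{thm:moments}
For every Artinian coefficient ring $A$ and every tuple $\br$ of local lifts to $A$,
\[
\lim_{X\to\infty}\frac1{|\cQ(X)|}\sum_{Q\in\cQ(X)}|\cF_Q(\br)|=|\fm_A|^{-h}.
\]
\end{thm}

The case $A=k$ is trivial. So let $A\to B$ be a small extension, and assume the theorem for $\br_B$. Put
\[
\Omega(X)=\{(Q,\rho):Q\in\cQ(X),\ \rho\in\cF_Q(\br_B)\},
\]
so that $|\Omega(X)|\sim|\fm_B|^{-h}|\cQ(X)|$. Let $n(Q,\rho)$ be the number of elements of $\cF_Q(\br)$ lifting $\rho$. We must show that the average of $n$ on $\Omega(X)$ tends to $q^{-h}$.

Proposition~\ref{prop:lifting} with $m=0$ shows that $n(Q,\rho)\leq|\Sel_Q^*|$. Applied repeatedly, it shows that $|\cF_Q(\br_B)|$ is at most a fixed power of $|\Sel^*_Q|$. There are two consequences. By Lemma~\ref{lem:step}, all of these quantities are $O(K^{|Q|})$ for a fixed $K$. By Proposition~\ref{prop:selmer}, every power of $|\Sel_Q^*|$ has bounded average on $\Omega(X)$.

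\subsection{Unramified Primes in the Level}

Let $u(Q,\rho)$ be the number of primes in $Q\cap\cI$ at which $\rho$ is unramified. Fix $m\geq1$ and write $(u)_m=u(u-1)\cdots(u-m+1)$.

A \emph{configuration} is a tuple $(Q,\rho,w_1,\dots,w_m)$ such that $\rho\in\cF_Q(\br_B)$, the $w_i\in\cI\setminus Q$ are distinct, $N(Q)\prod_iNw_i\leq X$, and $y_{w_i}(\rho)=0$ for all $i$. Write $\sum^*$ for a sum over configurations, and put $Q^+=Q\cup\{w_1,\dots,w_m\}$. Deleting $m$ unramified primes from the level shows that, for any function $\Phi$ on $\Omega(X)$,
\begin{equation}\label{eq:switch}
\sum_{\Omega(X)}(u)_m\,\Phi=\sum\nolimits^*\Phi(Q^+,\rho).
\end{equation}
Let $\bar u=|\fm_B|^{-1}\sum_{w\in\cI}1/Nw$, which tends to infinity with $X$ by \eqref{eq:count}.

\begin{lem}\label{lem:configs}
There is a constant $c_3$, independent of $m$, such that as $X\to\infty$
\[
\sum\nolimits^*1\sim\bar u^m|\Omega(X)|\qquad\text{and}\qquad\sum\nolimits^*|\Sel_Q^*|\leq(c_3+o(1))\,\bar u^m|\Omega(X)| .
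\]
\end{lem}

\begin{proof}
In either sum, replace the factors $\one[y_{w_i}(\rho)=0]$ by $|\fm_B|^{-1}$, one at a time. Each error is negligible by Lemma~\ref{lem:test}(a) and Proposition~\ref{prop:linear}, applied to the level $Q\cup\{w_j:j\neq i\}$. Here the choices of $\rho$, the weights, and the ways of decomposing this level are absorbed by the factor $K^{|Q|}$.

Next allow the $w_i$ to coincide or to lie in $Q$. Bound the indicator of the norm condition by $X/(N(Q)\prod Nw_i)$. Since the repeated prime has norm greater than $Y_0$, \eqref{eq:crude} shows that the added terms contribute $O(X(\log X)^{O(1)}/Y_0)$, which is negligible.

The first sum has now become
\[
|\fm_B|^{-m}\sum_{w_1,\dots,w_m\in\cI}\big|\Omega\big(X/\textstyle\prod_iNw_i\big)\big| .
\]
Since $Y_1^m=X^{o(1)}$, the inductive hypothesis and \eqref{eq:count} give $|\Omega(X/t)|\sim|\Omega(X)|/t$ uniformly for $1\leq t\leq Y_1^m$. This proves the first claim. The second follows in the same way, with $c_3$ a bound for the average of $|\Sel_Q^*|$ on $\Omega(X')$ for all large $X'$.
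\end{proof}

\begin{cor}\label{cor:resample}
We have $\sum_{\Omega(X)}n=\bar u^{-m}\sum^*n(Q^+,\rho)+o(|\Omega(X)|)$.
\end{cor}

\begin{proof}
By \eqref{eq:switch} and Lemma~\ref{lem:configs}, the average of $(u)_j$ is asymptotic to $\bar u^j$ for every $j$. The polynomial $(u)_m^2$ is $(u)_{2m}$ plus a combination of the $(u)_j$ with $j<2m$. Hence $((u)_m/\bar u^m-1)^2$ has average $o(1)$. Since $n^2$ has bounded average, the claim follows from the Cauchy--Schwarz inequality and \eqref{eq:switch}.
\end{proof}

\subsection{Varying the Unramified Primes}

\begin{prop}\label{prop:fourier}
Up to a negligible error,
\[
\Big|\sum\nolimits^*n(Q^+,\rho)-q^{-h}(1-q^{-m})\sum\nolimits^*1\Big|\leq mq^{2-m}\sum\nolimits^*|\Sel_Q^*| .
\]
\end{prop}

\begin{proof}
Fix a configuration and consider the sets $\Lambda(\xi)$ of Section~\ref{ss:selmer}. An element $\rho'\in\Lambda(\xi)$ has $y_{w_i}(\rho')\in k\epsilon$, and it has level $Q^+$ exactly when these $m$ elements vanish. Therefore
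\[
n(Q^+,\rho)=q^{-m}\sum_\xi\sum_{a\in k^m}W(\xi,a),\qquad W(\xi,a)=\sum_{\rho'\in\Lambda(\xi)\text{ full}}\psi\Big(\sum_ia_i\,y_{w_i}(\rho')/\epsilon\Big).
\]
If $\xi\neq0$, then every $\rho'\in\Lambda(\xi)$ is full. Indeed, the image of some inertia group meets $1+\epsilon\fg$ nontrivially, $\fg$ is irreducible, and $\rho$ is full.

For $J\subset\{1,\dots,m\}$ and $a\in k^m$, let $U(J,a)$ be the sum of $W(\xi,a)$ over all configurations and all $\xi$ with support $J$. We distinguish four cases.

\smallskip
\emph{Case 1: $J\neq\emptyset$ and $a=0$.} Here $W(\xi,0)=|\Lambda(\xi)|$, which is given by Proposition~\ref{prop:lifting}. The term $\phi=0$ contributes $q^{-h}(q-1)^{|J|}\sum^*1$. For $\phi\neq0$, choose $i\in J$ and sum first over $(w_i,\xi_i)$. By \eqref{eq:z}, the dependence on $w_i$ is through
\[
q\,\one[y_{w_i}(\rho)=0]\,\big(z(\phi,\Fr_{w_i})-q^{-1}\big).
\]
These terms are negligible in total, by Lemma~\ref{lem:test}(c) and Proposition~\ref{prop:linear}.

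\smallskip
\emph{Case 2: $J=\emptyset$ and $a\neq0$.} The set $\Lambda(0)$ does not depend on the $w_i$. Fix a full $\rho'$ in it, choose $i$ with $a_i\neq0$, and sum first over $w_i$. Then $U(\emptyset,a)$ is negligible by Lemma~\ref{lem:test}(b) and Proposition~\ref{prop:linear}.

\smallskip
\emph{Case 3: there are $i\neq j$ with $i\in J$ and $a_j\neq0$.} Fix $Q$, $\rho$, and the pairs $(w_l,\xi_l)$ for $l\neq i,j$. Let $\tilde\rho$ be as in Proposition~\ref{prop:lifting}. The deformation underlying an element of $\Lambda(\xi)$ can be written uniquely as
\[
\Big(1+\epsilon\Big(c+\sum_lc_{w_l,\xi_l}\Big)\Big)\tilde\rho,\qquad c\in H^1(\Gamma_{F,S_1\cup Q},\fg).
\]
For a class of this shape, \eqref{eq:conditions} holds automatically outside $S_1\cup Q$.

Fix in addition $c$ and the restrictions of $c_{w_i,\xi_i}$ and $c_{w_j,\xi_j}$ to the primes of $S_1\cup Q$. There are $O(K^{|Q|})$ choices, for a fixed $K$. The number of elements of $\Lambda(\xi)$ above the displayed deformation is now a constant, either $0$ or $\prod_{v\in S}|\fg^{\Gamma_v}|$. By \eqref{eq:perturb}, the argument of $\psi$ is
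\[
\sum_la_l\Big(y_{w_l}((1+\epsilon c)\tilde\rho)/\epsilon+\sum_{l'}y_{w_l}(c_{w_{l'},\xi_{l'}})\Big).
\]
The only terms which involve both $(w_i,\xi_i)$ and $(w_j,\xi_j)$ are
\[
a_j\,y_{w_j}(c_{w_i,\xi_i})+a_i\,y_{w_i}(c_{w_j,\xi_j}).
\]
All other terms, including the diagonal term $y_{w_i}(c_{w_i,\xi_i})$, depend on at most one of the two pairs. So do all the summation conditions, apart from $w_i\neq w_j$ and the bound on the norm. We absorb them into the coefficients $\omega$ and $\omega'$ of Proposition~\ref{prop:bilinear}, which we apply with $H=X/(N(Q)\prod_{l\neq i,j}Nw_l)$. Summing over the fixed data with \eqref{eq:crude} shows that $U(J,a)$ is negligible.

\smallskip
\emph{Case 4: all remaining terms.} Either $\xi=0$ and $a=0$, or $\xi$ and $a$ are supported at the same single index. For each configuration there are $1+m(q-1)^2\leq mq^2$ such pairs $(\xi,a)$, and each satisfies $|W(\xi,a)|\leq|\Sel_Q^*|$.

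\smallskip
Since $\sum_{J\neq\emptyset}(q-1)^{|J|}=q^m-1$, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:moments}]
Lemma~\ref{lem:configs}, Corollary~\ref{cor:resample} and Proposition~\ref{prop:fourier} give
\[
\limsup_{X\to\infty}\Big|\frac1{|\Omega(X)|}\sum_{\Omega(X)}n-q^{-h}\Big|\leq q^{-m}+c_3mq^{2-m}.
\]
The left side does not depend on $m$, so it is zero. This completes the induction.
\end{proof}

\begin{cor}\label{cor:moments}
Let $V\subset\Hom(\Rloc,A)$ be stable under $\Ghat(A)^S$. The average number of surjections $R_Q\to A$ whose restrictions to $S$ lie in $V$ tends to $|V|\,|\fm_A|^{-e}$.
\end{cor}

\begin{proof}
By Lemma~\ref{lem:groups}(2) these surjections correspond to full deformations. Each has trivial centralizer, so it occurs exactly $|\Ghat(A)|^{|S|}=|\fm_A|^{|S|\dim\fg}$ times in $\bigsqcup_{\br\in V}\cF_Q(\br)$.
\end{proof}

\begin{cor}\label{cor:torsion}
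For every $A$ and $\br$, the levels with $\cF_Q(\br)\neq\emptyset$ have positive lower density.
\end{cor}

\begin{proof}
The average of $|\cF_Q(\br)|$ has a positive limit, and the average of its square is bounded by Proposition~\ref{prop:selmer}. Apply the Cauchy--Schwarz inequality.
\end{proof}

\section{Random Rings and Geometric Lifts}\label{sec:rings}

Let $\mathscr R$ be the set of isomorphism classes of coefficient rings. Give it the topology generated by the \emph{basic sets} $\{R:R/\fm^n\cong A\}$. Any two basic sets are nested or disjoint, and every open set is a countable disjoint union of basic sets.

\subsection{The Limiting Measure}

\begin{lem}\label{lem:measure}
The laws of the rings $\mathsf R_g$ of \eqref{eq:model} converge in total variation to a probability measure $\mu$ on $\mathscr R$. For $\mu$-almost all $R$,
\begin{equation}\label{eq:dims}
\dim R\leq\max(0,d)\qquad\text{and}\qquad\dim R/p\leq\max(0,\dim(\Rloc/p)-e).
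\end{equation}
The rings satisfying \eqref{eq:dims} form an open set.
\end{lem}

\begin{proof}
Let $P_g=\Rloc[\![x_1,\dots,x_g]\!]$, and let $\fn_g$ be the ideal generated by $\fm_{\Rloc}$ and the products $x_ix_{i'}$. Condition on the images of the $f_i$ in $\fm/\fn_g=k^g$, and suppose that they span a subspace of codimension $j$. After invertible $\cO$-linear substitutions in the $f_i$ and in the $x_i$, we have $f_i\in x_{j+i}+\fn_g$ for $i\leq g-j$. The other $j+e$ relations are independent of these and of each other, and are Haar distributed in $\fn_g$. The quotient of $P_g$ by the first $g-j$ relations is $P_j$, and $\fn_g$ maps onto $\fn_j$. So the conditional law of $\mathsf R_g$ is a measure $\mu_j$ which does not depend on $g$.

The corank distribution of a uniform $(g+e)\times g$ matrix over $k$ converges to a probability distribution $(\pi_j)$. Hence the laws converge to $\mu=\sum_j\pi_j\mu_j$.

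A nonmaximal prime of $P_g$ has infinite index, hence Haar measure zero. So, almost surely, each relation lowers the dimension by one until it reaches zero, and likewise modulo $p$. Thus every $\mathsf R_g$ satisfies \eqref{eq:dims} almost surely, and the same follows for $\mu$.

Finally, $\dim R\leq t$ if and only if there are $n$ and $a_1,\dots,a_t\in\fm$ with $\fm^n\subset(a_1,\dots,a_t)+\fm^{n+1}$. For fixed $n$ this is a condition on $R/\fm^{n+1}$, which proves openness.
\end{proof}

We will sieve with Gaussian binomial coefficients. For $t\geq1$ one has $\sum_{j<J}(-1)^jq^{\binom j2}\binom tj_q=(-1)^{J-1}q^{\binom J2}\binom{t-1}{J-1}_q$. Consequently, for all $t\geq0$ and $J\geq1$,
\begin{equation}\label{eq:sieve}
\Big|\one[t=0]-\sum_{j<J}(-1)^jq^{\binom j2}\binom tj_q\Big|\leq q^{\binom J2}\binom tJ_q .
\end{equation}

\begin{thm}\label{thm:law}
For every basic set $\mathscr U$, the levels with $R_Q\in\mathscr U$ have density $\mu(\mathscr U)$. For every open set $\mathscr U$, they have lower density at least $\mu(\mathscr U)$.
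\end{thm}

\begin{proof}
The second claim follows from the first by Fatou's lemma. As $g\to\infty$, the proportion of homomorphisms $P_g\to A$ which are surjective tends to $1$. Each of them kills all the $f_i$ with probability $|\fm_A|^{-g-e}$. So the expectation of $|\Sur(\mathsf R_g,A)|$ tends to $|\Hom(\Rloc,A)|\,|\fm_A|^{-e}$. By Corollary~\ref{cor:moments}, this is also the limiting average of $|\Sur(R_Q,A)|$.

Fix $n$ and $A$ with $\fm_A^n=0$. For a surjection $f:R\to A$ with kernel $I$, put $t(f)=\dim I/(\fm I+\fm^n)$. Then $t(f)=0$ exactly when $f$ induces an isomorphism $R/\fm^n\cong A$. Define
\[
M_j(R)=\sum_{f\in\Sur(R,A)}\binom{t(f)}j_q .
\]
This counts pairs $(f,I')$ with $\fm I+\fm^n\subset I'\subset I$ and $\dim I/I'=j$. Sorting the pairs by the isomorphism class of $R/I'$ expresses $M_j(R)$ as a fixed finite linear combination of numbers $|\Sur(R,A')|$. So $M_j$ has the same limiting average $\overline M_j$ for the $R_Q$ as for the $\mathsf R_g$. By \eqref{eq:sieve}, it now suffices to show that $q^{\binom j2}\overline M_j\to0$.

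We estimate $\overline M_j$ in the model. There are $O(|\fm_A|^g)$ surjections $P_g\to A$. The kernel of each has at most $g+O(1)$ generators, because all but boundedly many of the variables can be replaced by elements of the kernel. So there are $O(q^{j(g+O(1)-j)})$ choices for $I'$. Each contains all the $f_i$ with probability $(|\fm_A|q^j)^{-g-e}$. Hence $\overline M_j\ll q^{-j^2+O(j)}$, as required.
\end{proof}

\begin{example}\label{ex:defectone}
Suppose $\Rloc$ is formally smooth and $d=0$, as for $\PGL_2$ over an imaginary quadratic field with smooth local conditions of regular weight. Then $P_g$ is regular of dimension $g+e$. Let $A$ be a finite complete intersection. The number of ideals of $P_g$ with quotient $A$ is asymptotic to $|\fm_A|^{g+e-1}/|\Aut A|$, and each is minimally generated by $g+e$ elements. Therefore the levels with $R_Q\cong A$ have density
\[
\frac1{|\fm_A|\,|\Aut A|}\prod_{i\geq1}(1-q^{-i}).
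\]
For instance, $R_Q\cong\cO/p^n$ with density $q^{1-n}\prod_{i\geq1}(1-q^{-i})$.
\end{example}

\subsection{Dimension and Geometric Lifts}\label{ss:geometric}

\begin{thm}\label{thm:dim}
For every level, $\dim R_Q\geq d$. For almost all levels, $R_Q$ satisfies \eqref{eq:dims}. In particular:
\begin{enumerate}
\item if $d\leq0$, then $R_Q$ is a finite ring for almost all $Q$;
\item if $d=1$ and $\Rloc$ is $\cO$-flat, then $R_Q$ is a finite $\cO$-module of positive rank for almost all $Q$.
\end{enumerate}
\end{thm}

\begin{proof}
The lower bound comes from the usual presentation over the local ring; compare \cite[\S4]{Kis} and \cite[\S4]{BG}. The ring $R_Q^\square$ classifying tuples $(\rho,(g_v)_{v\in S})$ is a power series ring over $R_Q$ in $|S|\dim\fg$ variables. It is an $\Rloc$-algebra through $r_v=g_v^{-1}\rho|_{\Gamma_v}g_v$. Put $s^*=\dim\Sel_Q^*$. By \eqref{eq:GW}, the relative tangent space has dimension $s^*-h$. The construction of $\ob$ in Proposition~\ref{prop:lifting} gives a complete relative obstruction theory with values in the dual of $\Sel_Q^*$. Hence $R_Q^\square$ is the quotient of a power series ring over $\Rloc$ in $s^*-h$ variables by $s^*$ elements, and $\dim R_Q\geq d$.

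The upper bounds follow from Lemma~\ref{lem:measure} and Theorem~\ref{thm:law}, and (1) is immediate. In (2) they give $\dim R_Q/p=0$, so $R_Q$ is finite over $\cO$. It has positive rank because its dimension is one.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $R_v'$ be the reduced flat quotient of $R_v^\square\otimes\cO_E$ with generic fiber $\cC_v$. It is stable under $\Ghat$-conjugation, which preserves irreducible components. By \cite[Theorem A]{BG}, its relative dimension is $\dim\fg$ if $v\nmid p$, and $\dim\fg+\sum_{\iota\mid v}\dim G^0/P_\iota$ if $v\mid p$. So the completed tensor product $R'$ of the $R_v'$ over $\cO_E$ is flat of dimension $1+e-\ell_0$.

Let $\Rloc$ be the image of $\widehat\bigotimes_vR_v^\square$ in $R'$. It is $\cO$-flat and conjugation-stable, and $R'$ is finite over it. Thus $d=1-\ell_0$.

A lift of type $\cC$ and level $Q$ defines a $\Zpbar$-point of $R_Q$, which determines it up to conjugacy. So Theorem~\ref{thm:dim} gives (2), and also the finiteness in (1). When $\ell_0=0$, it provides a $\Zpbar$-point of $R_Q$ for almost all $Q$. The corresponding point of $\Rloc$ extends to $R'$ by integrality. After composing with an automorphism of $\overline\QQ_p$ over $\cO[1/p]$, this extension is $\cO_E$-linear. Such an automorphism preserves $\rhobar$ and the level, so we obtain a lift of type $\cC$.
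\end{proof}

\begin{remark}
Suppose $\ell_0=0$. Theorem~\ref{thm:dim}(1) applies to any conjugation-stable quotient of $\Rloc$ of smaller dimension. So for almost all levels, \emph{every} lift of type $\cC$ avoids a given local locus of positive codimension. For $\PGL_2$ over $\QQ$, an example is the locus of ordinary lifts of a fixed regular weight which split at $p$.
\end{remark}

\subsection{Equidistribution}

\begin{thm}\label{thm:equi}
Suppose $\Rloc$ is formally smooth over $\cO$ and $d=1$. Give $\Hom(\Rloc,\cO)\cong(p\cO)^e$ its Haar probability measure, and let $U$ be a conjugation-stable compact open subset. Then the levels for which $R_Q=\cO$ and the universal deformation restricts to a point of $U$ have density $\vol(U)\prod_{i\geq1}(1-q^{-i})$.
\end{thm}

\begin{proof}
The set $U$ is the preimage of a set $U_B\subset\Hom(\Rloc,B)$ for some $B=\cO/p^n$. Let $b_Q$ be the number of homomorphisms $R_Q\to B$ which restrict to points of $U_B$, and let $t_Q$ be the dimension of the tangent space of $R_Q/p$. Since $\dim R_Q\geq1$, we have $t_Q=0$ if and only if $R_Q=\cO$. So we need the average of $b_Q\one[t_Q=0]$.

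Let $B_j=B\oplus k^j$ be the trivial square-zero extension. A surjection $R_Q\to B_j$ is a homomorphism to $B$ together with $j$ independent tangent vectors. The number of points of $\Hom(\Rloc,B_j)$ above $U_B$ is $\vol(U)|\fm_{B_j}|^e$. By Corollary~\ref{cor:moments}, the average of $b_Q\binom{t_Q}j_q$ therefore tends to $\vol(U)/|\GL_j(k)|$. Now apply \eqref{eq:sieve} and Euler's identity
\[
\sum_{j\geq0}\frac{(-1)^jq^{\binom j2}}{|\GL_j(k)|}=\prod_{i\geq1}(1-q^{-i}).\qedhere
\]
\end{proof}

\appendix

\section{Group-Theoretic Lemmas}\label{app:groups}

We use the following standard facts for very good $p\geq5$. The Lie algebra $\fg$ is simple and has a nondegenerate $G$-invariant form. The group $G(k)^+$ is nonabelian simple, and it is normal in $G(k)$ of index prime to $p$. By Steinberg's restriction theorem \cite{Ste}, the $\Gal(k/\FF_p)$-twists of $\fg$ are absolutely irreducible and pairwise nonisomorphic for $G(k)^+$. Hence $\fg$ is an irreducible $\FF_p[G(k)^+]$-module with endomorphism ring $k$.

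\begin{proof}[Proof of Lemma~\ref{lem:groups}]
(1) Since $G(k)^+$ is perfect, the subgroup $\Gal(L/F)$ of $G(k)\times\FF_p^\times$ contains $G(k)^+\times1$. This is a normal subgroup of index prime to $p$. So both modules are irreducible and nontrivial, and $H^1(\Gal(L/F),M)=0$ by (H2). A nonzero class therefore has nonzero restriction to $\Gamma_L$, and this restriction is surjective by irreducibility. An isomorphism $\fg\to\fg(1)$ would be a scalar, which would force $\kbar=1$. This contradicts (H3).

(2) A deformation defined over a proper subring of $A$ has image too small to be full. Conversely, suppose $R_Q\to A$ is surjective, and let $H=\rho(\Gamma_F)\cap\Ghat(A)$. The image of $H$ in $\fg\otimes\fm_A/\fm_A^2$ has the form $\fg\otimes V$ for a subspace $V$.

Suppose $V$ is proper. Then $A$ has a quotient of length two over which $\rho$ factors through $\rhobar(\Gamma_F)$. If this quotient is $k[\epsilon]$, the deformation over it is trivial by (H2), contradicting surjectivity. If it is $\cO/p^2$, then a long root element $u=u_\beta(1)\in G(k)^+$ has a lift of order $p$. But $\sum_{i<p}(\Ad u)^i=(\Ad u-1)^{p-1}=0$, since $(\Ad u-1)^3=0$. So every lift of $u$ has $p$-th power $u_\beta(p)\neq1$, which is again a contradiction.

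Thus $V=\fm_A/\fm_A^2$. As $[\fg,\fg]=\fg$, commutators of elements of $H$ generate each $\fg\otimes\fm_A^i/\fm_A^{i+1}$ with $i\geq2$. Hence $H=\Ghat(A)$.

(3) All $\Gamma_F$-composition factors of $\Ghat(A)$ are isomorphic to $\fg$, so $\Ghat(A)$ dies in the abelianization of $\rho(\Gamma_F)$. Each of its elements is therefore the image of a product of commutators in $\Gamma_F$. Such a product lies in the kernels of both $\rhobar$ and $\kappa$.
\end{proof}

\begin{lem}\label{lem:hyp}
Assume (H1). If $[F(\mu_p):F]$ is large enough in terms of the root datum of $G^0$ and the order of $G/G^0$, then (H2) holds and $\Gal(L/F)$ contains an element of Ramakrishna type.
\end{lem}

\begin{proof}
The assumption forces $p$ to be large. By \cite[Theorem A]{Gur}, a faithful representation in characteristic $p$ of dimension at most $p-2$ of a finite group with no nontrivial normal $p$-subgroup is semisimple. Applying this to extensions of $k$ by $\fg$ gives (H2).

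Let $m$ be the exponent of $G(k)/G(k)^+$, which is bounded. The group $\Gal(L/F)$ contains $(t,b^{2m})$ for all $t\in G(k)^+$ and $b\in\kbar(\Gamma_F)$. Choose $b$ with $b^{4m}\neq1$, and choose a root $\alpha$. In the simply connected cover, consider $\alpha^\vee(b^m)t'$, where $t'$ is a $k$-point of the split torus $(\ker\alpha)^0$. Each root $\beta\neq\pm\alpha$ is nontrivial on this torus, so it takes any given value on a proportion $O(1/q)$ of the $t'$. We may thus choose $t'$ so that the image $t$ of this element has $\beta(t)\notin\{1,b^{2m}\}$ for all such $\beta$. Then $(t,b^{2m})$ is of Ramakrishna type.
\end{proof}

\section{A Proof of Corollary~\ref{cor:hida}}\label{app:hida}

Let $v_1,v_2$ be the primes above $p$, so that $F_{v_i}=\QQ_p$. We say that $\rhobar$ is \emph{nearly ordinary and generic} if each $\rhobar|_{\Gamma_{v_i}}$ takes values in a Borel subgroup $B_i$, and $\beta\circ\rhobar|_{\Gamma_{v_i}}\notin\{1,\kbar\}$ for every root $\beta$. Lift $B_i$ to $\cO$. A lift is \emph{nearly ordinary} if at each $v_i$ it is $\Ghat$-conjugate into $B_i$.

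Let $T$ be the common torus quotient of the $B_i$. By local class field theory, the image of $1+p$ under a nearly ordinary lift is a point $\mathrm{wt}_i$ of the formal torus $\widehat T$. The weight is \emph{conjugate self-dual} if $\mathrm{wt}_2=w_0(\mathrm{wt}_1)^{-1}$, where $w_0$ is the longest element of the Weyl group.

\begin{proof}
Let $\mathfrak b$ be the Lie algebra of $B_i$ over $k$, and let $\mathfrak u$ be that of its unipotent radical. Genericity and local duality give
\[
H^0(\Gamma_{v_i},\fg/\mathfrak b)=H^2(\Gamma_{v_i},\mathfrak u)=H^2(\Gamma_{v_i},\mathfrak b)=0 .
\]
The first vanishing shows that a lift preserves at most one deformation of the Borel subgroup. So the nearly ordinary condition is closed, and it is represented by $\Ghat\times^{\widehat B_i}\mathrm{Lift}_{B_i}$, where $\mathrm{Lift}_{B_i}$ is the space of $B_i$-valued lifts. The other two vanishings, with the local Euler characteristic formula, show that it is formally smooth of relative dimension $\dim\fg+\dim\mathfrak b$ over $\cO$, and formally smooth over $\widehat T$.

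At the other primes of $S$ we impose no condition. There $R_v^\square$ is flat of relative dimension $\dim\fg$ by \cite{DHKM}. Since $h=\dim\fg$, the nearly ordinary condition defines a flat ring $\Rloc$ with
\[
d=1+2\dim\mathfrak b-\dim\fg=1+\rank G .
\]
By Theorem~\ref{thm:dim}, almost all $Q$ have $\dim R_Q=1+\rank G$ and $\dim R_Q/p\leq\rank G$. So the generic fiber has dimension $\rank G$.

Conjugate self-duality cuts out a flat conjugation-stable quotient of $\Rloc$ of codimension $\rank G$, for which $d=1$. By Theorem~\ref{thm:dim}(2), the corresponding quotient of $R_Q$ is finite over $\cO$ for almost all $Q$.
\end{proof}

\end{document}
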